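\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{main}{Main Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\bw}{\mathbf w}
\newcommand{\bn}{\mathbf n}
\newcommand{\bN}{\mathbf N}
\newcommand{\sJ}{\mathsf J}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Spherical maximal functions for all matrices]{Spherical Maximal Functions on Nilpotent Groups:\\ All Matrices and the Heisenberg Group $\mathbb H^1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the $L^p$ range of the spherical maximal operator on the group $\mathbb G_A\cong\R^{d+1}$ for every real $d\times d$ matrix $A$ and every $d\ge2$. Let $r$ be the least rank of $A-\mu$ over real $\mu\ne0$. For $p<\infty$, the operator is bounded on $L^p$ if and only if $r\ge 2$ and $p>\max\{\frac d{d-1},\frac{r+1}r\}$. In particular, the circular maximal operator on the Heisenberg group $\mathbb H^1$ is bounded on $L^p$ exactly when $p>2$.
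\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $d\ge2$, let $A$ be a real $d\times d$ matrix, and let $\mathbb G_A$ be $\R^d\times\R$ with the product $(x,u)\cdot(y,v)=(x+y,u+v+\ip{Ax}y)$. For $f\in C_c(\R^{d+1})$, put
\begin{equation}
\mathcal A_tf(x,u)=\int_{S^{d-1}}f(x-t\omega,u-t\ip{Ax}\omega)\,d\sigma(\omega),\qquad \mathcal M_Af=\sup_{t>0}|\mathcal A_tf|.
\end{equation}
When $A=0$, the theorems of Stein \cite{St} and Bourgain \cite{Bo} give $L^p$ boundedness for $p>\frac d{d-1}$. An invertible skew-symmetric $A$ gives a Heisenberg group, where Nevo and Thangavelu \cite{NeT} introduced the problem in 1997. In 2004, M\"uller and Seeger \cite{MS} and Narayanan and Thangavelu \cite{NaT} reached the range $p>\frac d{d-1}$ for $d\ge4$. Ryu and Seeger \cite{RS1} later covered all skew-symmetric matrices for $d\geq3$.

On $\mathbb H^1$, where $d=2$, no bound has been known for any finite $p$; see \cite{RS1,Ry}. Beltran, Guo, Hickman and Seeger \cite{BGHS} obtained the range $p>2$ for Heisenberg radial functions, and Lee and Lee \cite{LL} gave a simpler proof.

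The study of general $A$ is due to Kim \cite{K}. For $d\ge3$ he found the sharp range when $A$ has no real eigenvalue. He also found it when $A$ is invertible, its real eigenvalues are semisimple, and their largest multiplicity $m_A$ is not $d-1$. We remove all of these hypotheses, including $d\ge3$.

\subsection{Results}
\begin{definition}
Writing $A-\mu$ for $A-\mu\,\mathrm{Id}$, we set
$$r=r(A)=\min\{\rank(A-\mu):\mu\in\R\setminus\{0\}\}.$$
\end{definition}

\begin{main}\label{M1}
Let $d\ge3$ and $1\le p<\infty$. Then $\mathcal M_A$ is bounded on $L^p(\R^{d+1})$ if and only if
\begin{equation}\label{range}
r\ge2\quad\text{and}\quad p>\max\Big\{\frac d{d-1},\frac{r+1}r\Big\}.
\end{equation}
\end{main}

\begin{main}\label{M2}
Let $d=2$ and $1\le p<\infty$. Then $\mathcal M_A$ is bounded on $L^p(\R^3)$ if and only if \eqref{range} holds, that is, $A$ has no nonzero real eigenvalue and $p>2$. In particular, the circular maximal operator on $\mathbb H^1$ is bounded on $L^p$ for all $p>2$.
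\end{main}

\begin{remark}
Only geometric multiplicities enter \eqref{range}, and the eigenvalue $0$ plays no role. The case $m_A=d-1$, left open in \cite{K} and associated there with the range $p>2$, turns out to be unbounded for every finite $p$. We do not address the Sobolev regularity questions of \cite{K}.
\end{remark}

\begin{remark}
For a different family of operators, given by linearly tilted spheres, Ryu and Seeger \cite{RS2} found a necessary condition of the same form $p>\frac{r+1}{r}$, with failure at rank one. Ryu \cite{Ry} proved its sufficiency for a one-dimensional vertical space and $2\le r\le d-2$.
\end{remark}

\subsection{Idea of Proof}
Let $\tau$ and $\lambda$ be the radial and vertical frequencies. The $L^2$ theory is governed by the matrix $\lambda A+\tau$. Jordan blocks worsen the $L^2$ bounds, but only for $\omega$ in a thin slab, and on that slab the $L^1$ bound improves. This proves Main Theorem \ref{M1} unless $A$ is a single Jordan block. That case needs further orthogonality and, for $d=3$, a direct $L^3$ estimate.

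For $d=2$ the $L^2$ bound is critical, so any power gain on $L^3$ is enough. Locally, the averages have Fourier support near a cone in $\R^4$ swept out by planes. A broad--narrow argument in the style of Bourgain and Guth \cite{BG} gives a gain unless the cone contains a second family of planes; compare the multilinear approach of Lee and Vargas \cite{LV} to the Euclidean problem.

The Heisenberg cone does contain a second family, and there the gain comes from global geometry. The planes of that family form a non-integrable distribution, of the kind studied by An and Nurowski \cite{AN}. We turn non-integrability into a gain by the $L^p$-improving theorem for averages along curves \cite{CNSW,TW}. A non-compression condition is also what improves the universal estimates for H\"ormander operators in \cite{CG}.

\medskip\noindent{\bf Organization.}
Section 2 reduces the problem to a single frequency scale, and Section 3 contains the basic estimates. Sections 4 and 5 prove sufficiency in the two theorems, and Section 6 proves necessity. The Appendix passes from $1\le t\le2$ to all $t>0$.

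\medskip\noindent{\bf Notations.}
Constants may depend on $A$, on $p$ and on small exponents $\eta,\eta_0,\eta_1$. The letters $c,C$ denote positive constants that may change from line to line. A quantity is \emph{negligible} if it is $O(\Lambda^{-N})$ for every $N$, where $\Lambda$ is the frequency. We write $e(\theta)=(\cos\theta,\sin\theta)$, and $\sJ$ is the rotation of $\R^2$ by $\pi/2$.

\section{Reduction to Oscillatory Integral Operators}

\subsection{Frequency Decomposition}
Throughout,
$$\omega=x-y,\qquad a=t^2/2,\qquad q=a-|\omega|^2/2,\qquad s=u-v-\ip{Ax}\omega .$$
To a symbol $m(\omega,\tau,\lambda)$ we attach
$$T_mf(x,u,a)=\int k_m\,f(y,v)\,dy\,dv,\qquad k_m=\int e^{i(\tau q+\lambda s)}m(\omega,\tau,\lambda)\,d\tau\, d\lambda .$$
Let $[m]_p$ be the $L^p$ operator norm of $f\mapsto\sup_{1/2\le a\le2}|T_mf|$.

Choose a smooth $\chi_0(\omega)$ supported in $\frac14\le|\omega|\le4$ and equal to $1$ on $\frac12\le|\omega|\le3$. Let $1=\sum_\Lambda\chi_\Lambda(\tau,\lambda)$ be a smooth dyadic partition, $\Lambda=1,2,4,\dots$, and put $m_\Lambda=\chi_0\chi_\Lambda$. Then $\sum_\Lambda T_{m_\Lambda}f=(2\pi)^2t^{d-2}\mathcal A_tf$ for $1\le t\le2$.

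\begin{proposition}\label{local}
If $A\ne0$ and \eqref{range} holds with $p<\infty$, then $[m_\Lambda]_p\lesssim\Lambda^{-c}$ for some $c>0$.
\end{proposition}

The Appendix deduces from this that $\mathcal M_A$ is bounded. The case $A=0$ is \cite{St,Bo}. Since $[m_\Lambda]_\infty\lesssim1$, it is enough to treat $p$ close to the endpoint.

The operators $T_m$ commute with left translations of $\mathbb G_A$. So whenever $k_m$ is negligible and rapidly decreasing for $|s|\ge1$, we may assume that the functions involved are supported in a fixed ball.

\subsection{Uniform $L^2$ Estimates}
For fixed $\lambda$ define
$$T^\lambda_mf(x,\tau)=\int e^{i(\lambda\ip{Ax}y-\tau|\omega|^2/2)}m(\omega,\tau,\lambda)f(y)\,dy,$$
and let $\|m\|$ be the supremum in $\lambda$ of its norm from $L^2(dy)$ to $L^2(dx\,d\tau)$. By Plancherel's theorem, $T_m$ maps $L^2$ to $L^2(dx\,du\,da)$ with norm $O(\|m\|)$. If $|\tau|\lesssim\Theta$ on the support of $m$, the Cauchy--Schwarz inequality in $\tau$ gives
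\begin{equation}\label{sob}
[m]_2^2\lesssim\Theta\,\|m\|^2 .
\end{equation}
We record that
\begin{equation}\label{grad}
\nabla_y(\tau q+\lambda s)=\lambda Ay+(\lambda A+\tau)\omega .
\end{equation}

\subsection{A Pointwise Inequality}
Let $F_I$ be complex numbers indexed by $N\geq 2$ consecutive intervals $I$ of length $\ell$, and put $F_J=\sum_{I\subset J}F_I$. Fix $K\ge1$. Write $J\sim J'$ if $J,J'$ are dyadic unions of the $I$, of the same length $h\ge K\ell$, with $h\le\dist(J,J')\le4h$.

\begin{lemma}\label{point}
We have
$$\Big|\sum_IF_I\Big|\lesssim K\max_I|F_I|+(\log N)\max_{J\sim J'}\min(|F_J|,|F_{J'}|).$$
\end{lemma}
\begin{proof}
Let $M(h)$ be the largest $|F_U|$, where $U$ is a union of at most three consecutive dyadic intervals of length $h$. A competitor for $M(2h)$ consists of at most six intervals of length $h$. Let $J$ be the one with $|F_J|$ largest. Together with its neighbours it contributes at most $M(h)$. Each remaining $J'$ satisfies $J'\sim J$ and $|F_{J'}|\le|F_J|$. Iterate down to $h\approx K\ell$.
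\end{proof}

\section{Estimates of Oscillatory Integral Operators}

\begin{lemma}\label{crude}
Suppose that each $m(\cdot,\tau,\lambda)$ is a bump function adapted to a box inside a fixed ball. If $\mathsf s_i$ denote singular values, then
$$\|m\|^2\lesssim\sup_\lambda\int_{\{\tau:\,m(\cdot,\tau,\lambda)\ne0\}}\prod_{i=1}^d\big(1+\mathsf s_i(\lambda A+\tau)\big)^{-1}d\tau .$$
\end{lemma}
\begin{proof}
Fix $\tau$ and localize $x,y$ to unit cubes. The Fourier transform of $m$ in $\omega$ has bounded $L^1$ norm, so we may discard $m$. Up to functions of $x$ alone and of $y$ alone, the phase is $\ip{(\lambda A+\tau)x}y$. The singular value decomposition reduces us to the kernel $e^{i\mathsf sxy}$ on bounded intervals, whose norm is $O((1+\mathsf s)^{-1/2})$.
\end{proof}

Now fix $\mu\in\R$ and write
$$B=A-\mu,\qquad z=\mu+\tau/\lambda,\qquad\text{so that}\quad\lambda A+\tau=\lambda(B+z).$$
Let $D\subset\R^d$ be a symmetric convex body in the unit ball, and let $I$ be an interval of length $\ell\le1$ with centre $z_I=O(1)$. We say that $m$ is of \emph{type} $(D,I)$ if it is supported in $\omega\in CD$, $z\in I$, $|\lambda|\approx\Lambda$, and has bounded derivatives once $D$, $I$ and $\Lambda$ are rescaled to unit size.

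Put $s_I=s+(z_I-\mu)q$. Then $\tau q+\lambda s=\lambda(z-z_I)q+\lambda s_I$, so
\begin{equation}\label{kernel}
|k_m|\lesssim\Lambda^2\ell\,(1+\Lambda\ell|q|)^{-N}(1+\Lambda|s_I|)^{-N}1_{CD}(\omega).
\end{equation}
This is at most $C\Lambda^2\ell(1+\Lambda\ell|s|)^{-N}1_{CD}(\omega)$ for every $a$. Hence
\begin{equation}\label{L1}
[m]_1\lesssim\Lambda|D| .
\end{equation}

\begin{lemma}\label{schur}
Let $m$ be of type $(D,I)$. Let $\Pi$ be the orthogonal projection onto an $n$-dimensional subspace $E$, and let $\Omega\subset E$ be a symmetric convex body. Suppose that
\begin{equation}\label{incl}
c\,\Omega\subset\Pi\big((B+z)D+[-\ell,\ell]\,\omega\big)\subset C\Omega
\end{equation}
for all $(\omega,z)$ within $cD\times[-c\ell,c\ell]$ of the support of $m$. Then $\|m\|^2\lesssim\Lambda^{1-n}\ell|D|/|\Omega|$.
\end{lemma}
\begin{proof}
Cut the $x$- and $y$-spaces into translates of a small box comparable to $D$, and cut $I$ into $O(1)$ short intervals. Each $x$-box interacts with $O(1)$ of the $y$-boxes. After a Fourier expansion of $m$, we may replace $m$ by a smooth cutoff in $(x,z)$. By Minkowski's inequality we may also fix the component of $y$ in $E^\perp$.

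Put $\xi=y-y'\in E$ and $\bar y=(y+y')/2$. Up to a unimodular factor, the kernel of $T^*T$ is
$$|\lambda|\int e^{i\lambda\ip{(B+z)x-z\bar y}{\xi}}\,(\text{cutoff})\,dx\,dz .$$
Let $|\xi|_\Omega=\sup_{\zeta\in\Omega}\ip\zeta\xi$, and rescale $(x,z)$ to the unit cube. By \eqref{incl} the gradient of the phase is $\approx\Lambda|\xi|_\Omega$ throughout. The phase is quadratic, so its second derivatives are $O(\Lambda|\xi|_\Omega)$. Thus the kernel is $O(\Lambda\ell|D|(1+\Lambda|\xi|_\Omega)^{-N})$, and Schur's test on $E$ finishes the proof.
\end{proof}

\begin{lemma}\label{slab}
Let $k=\rank B\le d-1$, let $w_0\in\ker B^T$ be a unit vector, and let $D=\{|\omega|\le1:|\ip\omega{w_0}|\le\delta\}$. Let $I\subset[-C\epsilon,C\epsilon]$ have length $\approx\epsilon$. Suppose that $m$ is of type $(D,I)$ and is supported in $|\ip\omega{w_0}|\approx\delta$. If $\delta/\epsilon$ is large enough, then $\|m\|^2\lesssim\Lambda^{-k}\delta^{-1}$.
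\end{lemma}
\begin{proof}
Take $E=\ran B\oplus\R w_0$ and $\Omega=BD+[-\epsilon\delta,\epsilon\delta]w_0$. The set $BD$ contains a ball of radius $c\delta$ in $\ran B$, and its $k$-dimensional volume is $\gtrsim\delta$.

The components of $zD$ and $\ell\omega$ in $\ran B$ are $O(\epsilon)$, so they lie in a small multiple of $BD$. Their $w_0$-components are $O(\epsilon\delta)$ and $\approx\epsilon\delta$ respectively. So \eqref{incl} holds, with $n=k+1$ and $|\Omega|\gtrsim\epsilon\delta^2$.
\end{proof}

\section{Proof of Main Theorem \ref{M1}}

We prove Proposition \ref{local} for $d\ge3$. Using smooth cutoffs in the angle of $(\tau,\lambda)$, split $m_\Lambda$ into one part near each line $\tau=-\mu\lambda$, where $\mu\ne0$ is a real eigenvalue, one part near $\tau=0$, and a remainder.

\subsection{Away from the Nonzero Eigenvalues}\label{away}
On the remainder, $|\det(\lambda A+\tau)|\approx\Lambda^d$. Lemma \ref{crude} and \eqref{sob} give $[m]_2^2\lesssim\Lambda^{2-d}$, and clearly $[m]_1\lesssim\Lambda$. Interpolation gives decay for $\frac d{d-1}<p\le2$.

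Near $\tau=0$, localize dyadically to $|\tau|\approx\Theta\ll\Lambda$, the last piece being $|\tau|\lesssim\Theta=1$. There $\prod(1+\mathsf s_i)\gtrsim\max(\Theta^d,\Lambda)$, because $|\det(\lambda A+\tau)|\gtrsim|\tau|^d$ and $A\ne0$. Hence
\begin{equation}\label{zero}
[m]_2^2\lesssim\Theta^2\min(\Theta^{-d},\Lambda^{-1}),\qquad[m]_1\lesssim\Theta .
\end{equation}
For $0<\vartheta<1$ and $1\le p\le2$ this gives $[m]_p\lesssim\Theta^{1-d(1-\vartheta)/p'}\Lambda^{-\vartheta/p'}$. If $p'<d$, a small $\vartheta$ makes the sum over $\Theta$ at most $C\Lambda^{-c}$.

\subsection{Near a Nonzero Eigenvalue}
Fix such a $\mu$. Let $k=\rank B\ge r\geq2$, and let $n_1\ge n_2\ge\cdots$ be the sizes of the Jordan blocks of $\mu$. For small $z$, the matrix $B+z$ has $k$ singular values $\approx1$, and the others are $\approx|z|^{n_i}$. Put
$$L(m)=\Lambda^k\|m\|^2,\qquad G(m)=\Lambda^{-1}[m]_1 .$$
Interpolation with \eqref{sob} yields
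\begin{equation}\label{LG}
[m]_{(k+1)/k}\lesssim\big(L\,G^{k-1}\big)^{1/(k+1)} .
\end{equation}

Localize dyadically to $|z|\approx\epsilon\ge\Lambda^{-1}$. The piece $|z|\lesssim\Lambda^{-1}$ has $L,G\lesssim1$. For the other pieces, Lemma \ref{crude} gives
\begin{equation}\label{Lcrude}
L\lesssim\Lambda\epsilon\prod_i(1+\Lambda\epsilon^{n_i})^{-1}.
\end{equation}
As $k\ge2$, it follows that $[m]_2^2\lesssim\Lambda^{-1/n_1}$. By real interpolation it is therefore enough to prove a weak type bound $O(\Lambda^{C\eta})$ at $p=\frac{k+1}k$, for every $\eta>0$. In doing so we may split into $(\log\Lambda)^{O(1)}$ pieces.

Decompose dyadically in $\ip\omega{w_0}$. Where $|\ip\omega{w_0}|\approx\delta\ge C\epsilon$, Lemma \ref{slab} and \eqref{L1} give $LG^{k-1}\lesssim\delta^{k-2}\lesssim1$.

Where $|\ip\omega{w_0}|\lesssim\epsilon$, we have $G\lesssim\epsilon$ and $L\lesssim\epsilon^{1-n_1}$, which suffices if $k\ge n_1$. Otherwise $k=n_1-1$, so $\mu$ is the only eigenvalue and all other blocks have size one. If there is such a block, \eqref{Lcrude} gives $L\lesssim1$.

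There remains the case in which $B$ is a single nilpotent block of size $d$, so $k=d-1$, with $|z|\approx\epsilon$ and $|\ip\omega{w_0}|\lesssim\epsilon$.

\subsection{A Single Jordan Block}
Choose $w_i$ with $B^Tw_i=w_{i-1}$ for $1\le i<d$, and put
$$w(z)=\sum_{i=0}^{d-1}(-z)^iw_i,\qquad P_\omega(z)=\ip\omega{w(z)} .$$
The map $\omega\mapsto P_\omega$ identifies $\R^d$ with the polynomials of degree less than $d$. Let $\omega_*$ be the coefficient of $z^{d-1}$ in $P_\omega$. Then
\begin{equation}\label{poly}
P_{(B+z)\omega}(z')=(z-z')P_\omega(z')+\omega_*z'^{\,d}.
\end{equation}

The part where $|P'_\omega(0)|\lesssim\epsilon$ has $G\lesssim\epsilon^2$ and $L\lesssim\epsilon^{1-d}$, so $LG^{d-2}\lesssim\epsilon^{d-3}\le1$. After a dyadic decomposition we may thus assume that $P'_\omega(z)$ has a fixed sign and size $b\ge C\epsilon$ for all $|z|\lesssim\epsilon$.

For $\delta>0$ put $\ell=\min(\epsilon,\delta/b)$. Let $\delta_0$ be the smaller of $\epsilon$ and the solution $\delta$ of
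\begin{equation}\label{stop}
\ell\delta=\max(\epsilon^d,\Lambda^{\eta-1}\delta^{-1}).
\end{equation}
Split smoothly into the piece $|P_\omega(z)|\lesssim\delta=\delta_0$ and dyadic pieces $|P_\omega(z)|\approx\delta$ with $\delta_0<\delta\lesssim\epsilon$. Fix one piece $m$, and write $m=\sum_Im_I$ using a partition of unity in $z$ at scale $\ell$. Each $m_I$ is of type $(D_I,I)$, where
$$D_I=\{|\omega|\le1:\ |P_\omega(z_I)|\le\delta,\ |P_\omega'(z_I)|\le b\},\qquad|D_I|\approx\delta b .$$
We claim that
\begin{equation}\label{LI}
L(m_I)\lesssim\Lambda^\eta\delta^{-1},\qquad G(m_I)\lesssim\delta b .
\end{equation}

\begin{proof}[Proof of \eqref{LI}]
The second bound is \eqref{L1}. For the first, suppose that $|P_\omega(z)|\approx\delta>\delta_0$. Then $\epsilon^d\lesssim\ell\delta$, and hence $\epsilon^{d-1}\lesssim\delta$. We apply Lemma \ref{schur} with $E=\R^d$ and
$$\Omega=\{|\zeta|\le1:\ |P_\zeta(z_I)|\le\ell\delta,\ |P'_\zeta(z_I)|\le\delta,\ |P''_\zeta(z_I)|\le b\},\qquad|\Omega|\approx\ell\delta^2b .$$
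Since $\ell b\le\delta$ and $\ell\le\epsilon\le b$, replacing $z_I$ by another point of $I$ changes $D_I$ and $\Omega$ only by constant factors. The second inclusion in \eqref{incl} then follows from \eqref{poly}.

For the first inclusion, let $\zeta\in\Omega$ and $\alpha=P_\zeta(z)/P_\omega(z)=O(\ell)$. Then $P_{\zeta-\alpha\omega}(z')=(z-z')P_{\omega'}(z')$ with $\omega'\in CD_I$ and $\omega'_*=0$. By \eqref{poly}, $\zeta=\alpha\omega+(B+z)\omega'$. Lemma \ref{schur} now gives $L\lesssim\delta^{-1}$.

Now let $\delta=\delta_0$. For fixed $\tau$ the squared norm is $O((\Lambda\epsilon)^{-d})$, by the proof of Lemma \ref{crude}. It is also $O(\Lambda^{1-d}\delta)$. To see this, localize $\ip y{w(z)}$ to an interval of length $\delta$, freeze it, and use that $(B+z)^T$ is bounded below on $w(z)^\perp$. Thus $L\lesssim\min(\ell\epsilon^{-d},\Lambda\ell\delta)$, which is $O(\Lambda^\eta\delta^{-1})$ by the choice of $\delta_0$.
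\end{proof}

If $\ell\approx\epsilon$, there are $O(1)$ intervals, and \eqref{LG} and \eqref{LI} suffice. So from now on we assume
\begin{equation}\label{regime}
\ell=\delta/b\ll\epsilon,\qquad\epsilon^d\lesssim\ell\delta,\qquad\Lambda\ell\delta^2\gtrsim\Lambda^\eta .
\end{equation}

\subsection{The Case $d\ge4$}
Write $T_I=T^\lambda_{m_I}$. For distant $I,I'$ the $\tau$-supports are disjoint, so $T_I^*T_{I'}=0$.

The kernel of $T_IT_{I'}^*$ is an integral in $y$. By \eqref{grad}, its phase has gradient $\lambda[(B+z)\omega-(B+z')\omega']$ and Hessian $O(\Lambda|z-z'|)$. Differentiating \eqref{poly} gives
\begin{align*}
\ip{(B+z)\omega}{w'(z)}&=O(\delta),\\
\ip{(B+z')\omega'}{w'(z)}&=(z'-z)\big(P'_{\omega'}(z)+P'_{\omega'}(\tilde z)\big)+O(\delta)
\end{align*}
for some $\tilde z$ between $z$ and $z'$. If $|z-z'|\ge C\ell$, the derivative of the phase along $w'(z)$ is therefore $\approx\Lambda b|z-z'|\gtrsim\Lambda\delta$. The amplitudes are smooth at scale $\delta$, so each integration by parts gains a factor $\Lambda\delta^2\gtrsim\Lambda^\eta$. Thus $T_IT_{I'}^*$ is negligible.

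The Cotlar--Stein lemma gives $L(m)\lesssim\Lambda^\eta\delta^{-1}$. Also $G(m)\lesssim(\epsilon/\ell)\delta b=\epsilon b^2$, and $\delta^2\gtrsim b\epsilon^d$ by \eqref{regime}. Hence
$$LG^{d-2}\lesssim\Lambda^\eta\epsilon^{d/2-2}b^{2d-9/2}\lesssim\Lambda^\eta .$$

\subsection{The Case $d=3$}
Here we need a weak type bound on $L^{3/2}$. Linearize the supremum by a measurable $a=a(x,u)$. Let $|g|\le1$ be supported in a fixed ball, and put
$$F_I(y,v)=\int k_{m_I}\,g(x,u)\,dx\,du .$$
By duality it is enough to show that
\begin{equation}\label{L3}
\int\Big|\sum_IF_I\Big|^3\lesssim\Lambda^{2\eta}\|g\|_2^2 .
\end{equation}

The function $\int g(x,u)e^{i(\tau a(x,u)+\lambda u)}du$ has squared $L^2(dx\,d\tau\,d\lambda)$ norm $O(\Lambda\|g\|_2^2)$ on $|\tau|\lesssim\Lambda$. The $m_I$ have boundedly overlapping supports in $(\tau,\lambda)$. So \eqref{LI} gives
\begin{equation}\label{FI}
\sum_I\|F_I\|_2^2\lesssim\Lambda^\eta(\Lambda\delta)^{-1}\|g\|_2^2,\qquad\|F_I\|_\infty\lesssim\Lambda\delta .
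\end{equation}

Apply Lemma \ref{point} with a large constant $K$. The term $\sum\int|F_I|^3$ is acceptable by \eqref{FI}. It remains to sum $\int|F_J|^2|F_{J'}|$ over $J\sim J'$. Let $h=|J|\ge K\ell$.

Take $\phi\approx(1+|\cdot|)^{-4}$ with $\widehat\phi$ compactly supported. Let $\beta_I\ge0$ be a bump function adapted to $D_I$, equal to $1$ on the $\omega$-support of $m_I$ and supported where $|P'_\omega(z_I)|\approx b$. By \eqref{kernel},
$$|F_I|\lesssim W_I:=\Lambda^2\ell\int|g|\,\beta_I(\omega)\,\phi(\Lambda\ell q)\,\phi(\Lambda s_I)\,dx\,du .$$

Put $w(z,z')=w_0-\frac{z+z'}2w_1+zz'w_2$. Expand \eqref{poly} about $z_I$, use \eqref{regime}, and polarize. For $\omega$ within $cD_I$ of $\operatorname{supp}\beta_I$ and $z,z'=z_I+O(h)$, we obtain
\begin{equation}\label{pol}
\begin{aligned}
\ip{(B+z_I)\omega}{w(z,z')}&=c_I(\omega)(z-z_I)(z'-z_I)+O(\delta h),\\
\ip\omega{w(z,z')}&=O(bh).
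\end{aligned}
\end{equation}
Here $c_I(\omega)=3\omega_*z_I-P'_\omega(z_I)$ has size $b$.

\smallskip\noindent{\bf Step 1: orthogonality.}
Let $I_1,I_2\subset J$ and $I_3\subset J'$ have centres $z_1,z_2,z_3$, with $|z_1-z_2|\ge C\ell$. We show that $\int F_{I_1}\overline{F_{I_2}}W_{I_3}$ is a negligible multiple of $\|g\|_2^2$.

Each factor is a superposition of waves $e^{i(\tau_jq+\lambda_js)}$ with $\tau_j=\lambda_j(z_j-\mu)+O(\Lambda\ell)$. Moreover $|\lambda_1|\approx\Lambda$ and $|\lambda_2|,|\lambda_3|\lesssim\Lambda$. Integration in $v$ forces $\lambda_1-\lambda_2+\lambda_3=0$, which cancels the terms $\lambda_jAy$ in \eqref{grad}.

By \eqref{pol}, the $y$-derivative of the total phase along $w(z_2,z_3)$ is
$$\lambda_1c_{I_1}(\omega_1)(z_2-z_1)(z_3-z_1)+O(\Lambda\delta h),$$
which has size $\gtrsim\Lambda\delta h$. The second derivative is $O(|\tau_1-\tau_2+\tau_3|)=O(\Lambda h)$, and the amplitudes are smooth at scale $\delta$. So each integration by parts gains $\Lambda h\delta^2\gtrsim\Lambda^\eta$. Up to a negligible error, therefore,
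\begin{equation}\label{orth}
\int|F_J|^2|F_{J'}|\lesssim\sum_{I\subset J}\sum_{I'\subset J'}\int|F_I|^2W_{I'} .
\end{equation}

\smallskip\noindent{\bf Step 2: averaging the weight.}
Fix $I\subset J$ and $I'\subset J'$. The vector field
$$X=\ip{w(z_I)}{\nabla_y}+\ip{Ay}{w(z_I)}\partial_v$$
preserves Lebesgue measure. By \eqref{poly},
$$X(\tau q+\lambda s)=\lambda\big[(z-z_I)P_\omega(z_I)+\omega_*z_I^3\big].$$
By \eqref{regime}, both this expression and $\delta^{-1}$ are $O(\Lambda\ell\delta)$. Hence $XF_I=\Lambda\ell\delta\,\widetilde F_I$, where $\widetilde F_I$ comes from a symbol of the same type and support as $m_I$. So the $\widetilde F_I$ also satisfy \eqref{FI}.

Let $\overline W$ be the average of $W_{I'}$ along the flow of $X$ over times at most $c(\Lambda h\delta)^{-1}$ in absolute value. The one-dimensional Sobolev inequality gives
$$\int|F_I|^2W_{I'}\lesssim\int\big(|F_I|^2+|\widetilde F_I|^2\big)\overline W .$$

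Fix $(x,u)$. During this time $\omega$ moves by $O(c\delta)$, so \eqref{pol} applies to $I'$ whenever the segment meets the support of $\beta_{I'}$. It gives
$$|Xs_{I'}|=|\ip{(B+z_{I'})\omega}{w(z_I)}|\approx bh^2,\qquad|Xq|+|Xs|\lesssim bh .$$
Thus $s$ changes by $O((\Lambda\ell)^{-1})$, and the average of $\phi(\Lambda s_{I'})^{1/2}$ is $O(\ell/h)$. Since $\phi(\Lambda\ell q)\phi(\Lambda s_{I'})^{1/2}\lesssim(1+\Lambda\ell|s|)^{-2}$, we get
$$\overline W\lesssim\frac\ell h\,\Lambda^2\ell\int1_{CD_{I'}}(\omega)(1+\Lambda\ell|s|)^{-2}dx\,du\lesssim\frac\ell h\,\Lambda\delta .$$

There are $h/\ell$ intervals $I'\subset J'$. So \eqref{orth} is at most $C\Lambda\delta\sum_{I\subset J}(\|F_I\|_2^2+\|\widetilde F_I\|_2^2)$. Summing over $J\sim J'$ and using \eqref{FI} proves \eqref{L3}. This completes the proof of Proposition \ref{local} for $d\ge3$.

\section{Proof of Main Theorem \ref{M2}}

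Let $d=2$, and let $A\ne0$ have no nonzero real eigenvalue. Then either $A$ has no real eigenvalue or $A$ is nilpotent. The $L^2$ estimates of Section \ref{away} hold for $d=2$ and give $[m_\Lambda]_2\lesssim\log\Lambda$. So it is enough to prove a restricted strong type bound $O(\Lambda^{-c})$ on $L^3$.

\subsection{Reduction to a Level Set Estimate}
Fix a small $\eta>0$. Put $\nu=\Lambda^{-\eta/4}$ if $A$ is nilpotent, and $\nu=1$ otherwise.

In the nilpotent case we first remove the dyadic pieces $|\tau|\approx\epsilon\Lambda$ with $\epsilon\lesssim\nu$. Take $\mu=0$ in Section 3. The part $|\ip\omega{w_0}|\lesssim\epsilon^{1/2}$ has $[m]_2\lesssim1$ by \eqref{zero}, and $[m]_\infty\lesssim\epsilon^{1/2}$ by \eqref{kernel}. The parts $|\ip\omega{w_0}|\approx\delta\ge\epsilon^{1/2}$ have $[m]_2^2\lesssim\epsilon/\delta$ by Lemma \ref{slab}, and $[m]_\infty\lesssim1$. So the removed pieces contribute $O(\nu^{1/7})$ on $L^3$.

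In all cases we are left with a symbol $m=\chi_0(\omega)\chi(\tau,\lambda)$ on whose support $|\det(\lambda A+\tau)|\gtrsim\nu^2\Lambda^2$. Thus $\|m\|^2\lesssim\nu^{-2}\Lambda^{-1}$.

\begin{proposition}\label{level}
Let $\eta$ be small enough. If $|f|\le1$ is supported in a fixed ball and $F=T_mf$, then
$$\big|\{(x,u,a):\tfrac12\le a\le2,\ |F|\ge\Lambda^{-\eta}\}\big|\lesssim\Lambda^{-1-\eta}\|f\|_2^2 .$$
\end{proposition}

Since $|F|\lesssim1$, the proposition implies
$$\int_{1/2\le a\le2}|F|^3\lesssim\Lambda^{-\eta}\|F\|_2^2+\Lambda^{-1-\eta}\|f\|_2^2\lesssim\Lambda^{-1-\eta/2}\|f\|_2^2 .$$
The function $\Lambda^{-1}\partial_aF$ has the same form as $F$. Sobolev's inequality in $a$ then gives $\|\sup_a|F|\|_3^3\lesssim\Lambda^{-\eta/2}\|f\|_2^2$, which is the required bound. It remains to prove Proposition \ref{level}.

\subsection{Three Known Results}\hfill

(A) \emph{Multilinear restriction} \cite[Sections 1--2]{BCT}. Let four compact hypersurfaces in $\R^4$ have bounded $C^2$ norms, and let their unit normals have determinant at least $\gamma$ in absolute value. Let $\widehat{G_j}$ be supported in the $O(K^{-1})$-neighbourhood of the $j$th one. Then on any ball of radius $K$,
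$$\int\prod_{j=1}^4|G_j|^{2/3}\lesssim\gamma^{-C}K^{-4/3+1/100}\prod_{j=1}^4\|G_j\|_2^{2/3}.$$
The polynomial dependence on $\gamma$ follows from the case $\gamma\approx1$. Cut the surfaces into pieces of diameter $\gamma^C$, make the normals orthogonal by a linear map, and dilate. The same argument allows $C^2$ norms of size $\gamma^{-O(1)}$.

\smallskip
(B) \emph{Decoupling for cones in $\R^3$} (\cite{BD}, extended to general cones by the argument of \cite{PS}). Let $\bN(\theta)\in\R^3$ have bounded derivatives and satisfy $|\bN\wedge\bN'\wedge\bN''|\ge\kappa$ on $O(1)$ intervals. For $\gamma$-separated $\theta$ in these intervals, let $\widehat{g_\theta}$ be supported in
$$\{\xi:\ |\ip\xi{\bN(\theta)}|\lesssim\gamma^2,\ |\ip\xi{\bN'(\theta)}|\lesssim\gamma,\ \kappa\lesssim|\xi|\lesssim1\}.$$
Then
$$\Big\|\sum g_\theta\Big\|_4\lesssim\kappa^{-C}\gamma^{-1/100}\Big(\sum\|g_\theta\|_4^2\Big)^{1/2}.$$
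The dependence on $\kappa$ follows by cutting into intervals of length $\kappa^2$. On each of them a linear map and a rescaling make $\bN$ close to $(1,\theta,\theta^2)$.

\smallskip
(C) \emph{$L^p$ improving} (\cite{CNSW}; \cite[Theorem 1.10]{TW}). Let $\pi_1,\pi_2$ be submersions of a manifold, with one-dimensional fibres tangent to nonvanishing vector fields $X_1,X_2$. Suppose that $X_1,X_2$ and their iterated brackets span every tangent space. Then for each compact set $\mathcal X$ there is $c>0$ such that
$$|\mathcal X\cap\pi_1^{-1}(E_1)\cap\pi_2^{-1}(E_2)|\lesssim(|E_1|\,|E_2|)^{1/2+c}.$$

\subsection{A Lemma on Ruled Cones}
Let $\Gamma(\theta,\psi)=\cos\psi\,\Gamma_1(\theta)+\sin\psi\,\Gamma_2(\theta)\in\R^4$, with $0\le\theta\le2\pi$. Given a large $K$ and a small $c>0$, we consider two settings.

\smallskip
(I) $\Gamma_1=(e(\theta),1,0)$ and $\Gamma_2=(A^Te(\theta),0,1)$, where $A$ is as above and is not a linear combination of $\mathrm{Id}$ and $\sJ$. The sets $\Psi_1=\Psi_2$ consist of all $\psi$, with the restriction $|\cos\psi|\gtrsim K^{-c}$ if $A$ is nilpotent.

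(II) $\Gamma_1=(e(\theta/2),0)$ and $\Gamma_2=(0,e(\theta/2))$. The intervals $\Psi_1,\Psi_2$ satisfy $|\sin(\psi_1-\psi_2)|\gtrsim1$ for $\psi_i\in\Psi_i$.

\begin{lemma}\label{ruled}
There are $c_1,c_2>0$ such that the following holds for all sufficiently small $c>0$, with $\gamma=K^{-c_2}$. For $i=1,2$ let $G^i=\sum G^i_{\vartheta,\varpi}$. Here $\vartheta$ runs over consecutive $\theta$-intervals of length $\approx K^{-1}$, and $\varpi$ over consecutive intervals of length $\approx\gamma$ in $\Psi_i$. Suppose that $G^i_{\vartheta,\varpi}$ has Fourier support within $O(K^{-1})$ of $\{R\Gamma(\theta,\psi):R\approx1,\ \theta\in\vartheta,\ \psi\in\varpi\}$, and that
$$|G^i_{\vartheta,\varpi}|+\Big|\sum_\varpi G^i_{\vartheta,\varpi}\Big|\le K^{-1}.$$
Then
$$\big|\{\min(|G^1|,|G^2|)\ge K^{-c}\}\big|\lesssim K^{-c_1}\sum_{i,\vartheta,\varpi}\|G^i_{\vartheta,\varpi}\|_2^2 .$$
\end{lemma}

\begin{proof}
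Group the pieces of each $G^i$ into \emph{caps} $\varsigma$, of size $\gamma\times\gamma$ in $(\theta,\psi)$. Then $|G_\varsigma|+|\nabla G_\varsigma|\lesssim\gamma$. The Fourier supports of the pieces overlap $O(K^{2c})$ times. So it is enough to gain a fixed power of $K$ over $\Sigma=\sum_\varsigma\|G_\varsigma\|_2^2$.

The normal $\bn(\theta,\psi)$ to the cone is given by $\ip\bn\xi=\det(\xi,\Gamma_1,\Gamma_2,\partial_\theta\Gamma)$. Cover $\R^4$ by balls $\mathsf B$ of radius $\gamma^{-2}$. Call $\varsigma$ \emph{significant} for $\mathsf B$ if $\sup_{\mathsf B}|G_\varsigma|\ge\gamma^3$. The other caps contribute $O(\gamma)$ on $\mathsf B$.

Select significant normals one at a time, each as far as possible from the span of the previous ones. This yields one of two alternatives. Either $\mathsf B$ is \emph{broad}: there are four significant caps on which $|\det(\bn_1,\dots,\bn_4)|\gtrsim\gamma^4$ throughout. Or $\mathsf B$ is \emph{narrow}: there is a unit vector $\xi_0$ with
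\begin{equation}\label{narrow}
|\ip\bn{\xi_0}|\lesssim\gamma\quad\text{on all significant caps.}
\end{equation}

\smallskip\noindent{\bf Broad balls.}
Let $\varphi$ be a Schwartz weight for a ball of radius $K$, with Fourier support in $|\xi|\le K^{-1}$. Orthogonality in $\vartheta$ and the pointwise hypothesis give
$$\|\varphi G_\varsigma\|_2^2\lesssim K^{2c}\cdot K\cdot K^{-2}\cdot K^4=K^{3+2c}.$$
Apply (A) to the functions $\varphi G_{\varsigma_j}$ for four caps as above. Bound $\prod\|\varphi G_{\varsigma_j}\|_2^{2/3}$ by $CK^{1+c}\sum\|\varphi G_{\varsigma_j}\|_2^2$, and sum over the balls of radius $K$. We get
$$\int\prod_j|G_{\varsigma_j}(\cdot+h_j)|^{2/3}\lesssim\gamma^{-C}K^{-1/4}\Sigma$$
for all translations $h_j$.

A significant $G_\varsigma$ is $\gtrsim\gamma^3$ on a ball of radius $\approx\gamma^2$ centred in $\mathsf B$. Integrate over $|h_j|\lesssim\gamma^{-2}$ and sum over the quadruples of caps. It follows that the broad balls have total measure $O(\gamma^{-C}K^{-1/4}\Sigma)$. Fix $c_2$ so small that $\gamma^{-C}\le K^{1/8}$.

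\smallskip\noindent{\bf The degenerate vectors.}
Given a unit vector $\xi_0$, define $\bN(\theta)\in\xi_0^\perp$ by $\ip\bN\xi=\det(\xi,\xi_0,\Gamma_1,\Gamma_2)$. Then
\begin{equation}\label{NN}
\ip\bN\Gamma=0,\qquad\ip{\bN'}\Gamma=\pm\ip\bn{\xi_0}.
\end{equation}
Let $\mathcal Z$ be the set of $\xi_0$ for which $\bN\wedge\bN'\wedge\bN''\equiv0$. We claim that for each $\xi_0\in\mathcal Z$ there are an index $i$ and a trigonometric polynomial $\mathsf q$, of degree at most two in $\theta$ or $\theta/2$ and with $\sup|\mathsf q|\approx1$, such that
\begin{equation}\label{deg}
|\ip{\bn(\theta,\psi)}{\xi_0}|\gtrsim K^{-c}|\mathsf q(\theta)|\quad\text{for }\psi\in\Psi_i .
\end{equation}
Indeed, by analyticity $\bN$ stays in a plane. So $\det(\xi_1,\xi_0,\Gamma_1,\Gamma_2)\equiv0$ for some $\xi_1\notin\R\xi_0$.

In setting (II), write $\xi_j=(\xi_j',\xi_j'')$. The identity says that the binary forms $\ip{\xi_1'}\cdot\ip{\xi_0''}\cdot$ and $\ip{\xi_1''}\cdot\ip{\xi_0'}\cdot$ agree. By unique factorization, $\xi_0'$ and $\xi_0''$ are dependent, so $\xi_0=(g\cos\psi_0,g\sin\psi_0)$ with $|g|=1$. Then
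$$|\ip\bn{\xi_0}|=\tfrac12|\ip g{\sJ e(\theta/2)}\sin(\psi-\psi_0)|,$$
and \eqref{deg} holds for one of the two $\Psi_i$.

In setting (I), write $\operatorname{span}(\xi_0,\xi_1)$ as the kernel of a surjection $(\xi',\tau,\lambda)\mapsto M\xi'+\tau p_1+\lambda p_2\in\R^2$. The identity becomes
$$\det(Me+p_1,\ MA^Te+p_2)=0\quad\text{for all }e\in S^1.$$
By the hypothesis on $A$, the function $\det(e,A^Te)$ is not constant on $S^1$. So the second harmonic gives $\det M=0$, and then the constant term gives $\det(p_1,p_2)=0$. By surjectivity, $M=\ip\cdot ge_0$ and $p_j=\alpha_jp_0$, where $e_0,p_0$ are independent, $g\ne0$ and $(\alpha_1,\alpha_2)\ne0$. The first harmonic now gives $\alpha_1Ag=\alpha_2g$.

Hence $\mathcal Z$ is empty unless $A$ is nilpotent. In that case $Ag=0$ and $\alpha_2=0$, so $\xi_0=(\xi',0,\lambda)$ with $\xi'\in\ran A^T$. Since $A^T$ has rank one,
$$\ip\bn{\xi_0}=\pm\cos\psi\,\det\big(\xi'-\lambda A^Te(\theta),e'(\theta)\big).$$
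The determinant does not vanish identically, and \eqref{deg} follows by compactness.

\smallskip\noindent{\bf Narrow balls.}
We use that a trigonometric polynomial of degree at most $n$ is below $\kappa$ times its maximum only on $O(1)$ intervals, of total length $O(\kappa^{1/(2n)})$. By hypothesis, $\theta$-intervals of total length $\ll K^{-c}$ contribute $\ll K^{-c}$ to $G^i$.

Suppose first that $\dist(\xi_0,\mathcal Z)\le K^{-10c}$. By \eqref{narrow} and \eqref{deg}, for one $i$ all significant caps of $G^i$ lie over intervals of total length $O(K^{-2c})$. So $|G^i|<K^{-c}$ on $\mathsf B$.

Otherwise, apply \L ojasiewicz's inequality to the polynomial $\xi_0\mapsto\int|\bN\wedge\bN'\wedge\bN''|^2d\theta$. After discarding $O(1)$ intervals of total length $\ll K^{-c}$, we obtain
$$|\bN\wedge\bN'\wedge\bN''|\ge K^{-Cc}.$$
From $\bN=\pm*(\xi_0\wedge\Gamma_1\wedge\Gamma_2)$ we have
$$|\bN\wedge\bN'|\lesssim|\ip{\bN'}{\Gamma_1}|+|\ip{\bN'}{\Gamma_2}|,\qquad|\bN|\lesssim\dist(\Gamma,\R\xi_0).$$
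By the first inequality, \eqref{narrow} and \eqref{NN}, only $O(K^{Cc})$ significant caps lie over each remaining interval of length $\gamma$. By the second inequality, \eqref{NN} and Taylor's formula, their projections to $\xi_0^\perp$ lie in the sets of (B), with $\kappa=K^{-Cc}$.

Let $G'$ be the sum of these caps of $G^1$. Then $|G'|\ge K^{-c}/2$ at the points of $\mathsf B$ where $|G^1|\ge K^{-c}$. Multiply by a weight $\varphi_{\mathsf B}$ with Fourier support in $|\xi|\le\gamma^2$, and apply (B) on each translate of $\xi_0^\perp$. Since $|G_\varsigma|\lesssim\gamma$,
$$\int_{\mathsf B}|G'|^4\lesssim K^{Cc}\gamma^{-1-1/25}\sum_\varsigma\|\varphi_{\mathsf B}G_\varsigma\|_4^4\lesssim K^{Cc}\gamma^{24/25}\sum_\varsigma\|\varphi_{\mathsf B}G_\varsigma\|_2^2 .$$
Apply Chebyshev's inequality and sum over $\mathsf B$. For $c\ll c_2$ this proves the lemma, with $c_1=\min(\frac1{10},\frac{c_2}2)$.
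\end{proof}

\subsection{Wave Packets}
Use the coordinates $\bw=(x,w_1,w_2)=(x,a-|x|^2/2,u-\ip{Ax}x)$. Then
$$q=w_1+\ip xy-|y|^2/2,\qquad s=w_2+\ip{Ax}y-v$$
are affine in $\bw$. Up to a negligible error, $F(\bw)=\int\check\chi(q,s)f\,dy\,dv$, and only a compact set of $\bw$ matters.

Suppose that $A=\alpha\,\mathrm{Id}+\alpha'\sJ$, so that $\alpha'\ne0$. Then $(s-\alpha q)/\alpha'$ is the function $s$ for the matrix $\sJ$, in the variables $(v-\alpha|y|^2/2)/\alpha'$ and $(w_2-\alpha w_1)/\alpha'$. This substitution changes $\chi$ only by a linear map. So we may assume that either $A=\sJ$ or $A$ is as in setting (I).

Let $\rho\approx\Lambda^{\eta_0-1/2}$, with $\eta_0>0$ small and $\pi/\rho$ an integer. Tile the $\bw$-space by cubes $Q$ and the $(y,v)$-space by cubes $\Box$, all of side $\rho$. On $Q$, only those $\Box$ within $C\rho$ of the curve $\{q=s=0\}$ of the centre $\bw_Q$ contribute. Group them by the angle $\theta\in2\rho\mathbb Z\cap[0,2\pi)$ of $\omega$ along this curve. Let $f_{Q,\theta}$ be the restriction of $f$ to the $O(1)$ cubes in one group.

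Split $\chi=\sum_{\psi\in\rho\mathbb Z/2\pi\mathbb Z}\chi_\psi$ smoothly, according to $\arg(\tau+i\lambda)=\psi+O(\rho)$. Since $\Lambda\rho\approx\Lambda^{2\eta_0}/\rho$, there is a bounded function $\varphi_Q$ with Fourier support in $|\xi|\le\Lambda\rho$ that equals $1$ on $Q$ and $0$ off $2Q$, up to negligible, rapidly decreasing errors. Put
$$H_{Q,\theta,\psi}(\bw)=\varphi_Q(\bw)\int\check\chi_\psi(q,s)f_{Q,\theta}\,dy\,dv .$$
On $Q$ we have $F=\sum_{\theta,\psi}H_{Q,\theta,\psi}$, up to a negligible error.

Given $(\bw,\theta,\psi)$, let $(y,v)$ be the point of the curve of $\bw$ with $\omega=te(\theta)$. Let
$$\xi=-\big((\cos\psi+A\sin\psi)\omega+Ay\sin\psi,\ -\sin\psi\big).$$
Then $|\xi|\approx1$, and we define $\pi_2(\bw,\theta,\psi)=(y,v,\xi/|\xi|)\in\R^3\times S^2$. On a fixed compact subset of $\R^3\times S^2$, define
$$\mathcal E(y,v,\xi_0)=\Lambda^{-10}\|f\|_2^2+\sum_{\dist(\Box,(y,v))\le C\rho}\ \int_{|\xi/|\xi|-\xi_0|\le C\rho}|\widehat{f1_\Box}(\xi)|^2d\xi .$$
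Then $\int\mathcal E\lesssim\rho^5\|f\|_2^2$.

\begin{lemma}\label{packets}\hfill
\begin{enumerate}
\item[(a)] After a linear map depending on $Q$, bounded together with its inverse, $H_{Q,\theta,\psi}$ has Fourier support within $O(\Lambda\rho)$ of $\{R\Gamma(\theta,\psi):R\approx\Lambda\}$. Here $\Gamma$ is given by the formula in (I).
\item[(b)] $\|\sum_{\psi\in J}H_{Q,\theta,\psi}\|_\infty\lesssim\rho\log\Lambda$ for every interval $J$.
\item[(c)] $\|H_{Q,\theta,\psi}\|_2^2\lesssim\rho^3\mathcal E$ at every point within $O(\rho)$ of $\pi_2(\bw_Q,\theta,\psi)$.
\item[(d)] $\sum_{Q,\theta,\psi}\|H_{Q,\theta,\psi}\|_2^2\lesssim\rho^2\nu^{-2}(\log\Lambda)\|f\|_2^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
The frequency of $e^{i(\tau q+\lambda s)}$ in $\bw$ is $((\tau+\lambda A^T)y,\tau,\lambda)$, and $y=x_Q-t_Qe(\theta)+O(\rho)$. This gives (a).

The function $\sum_{\psi\in J}\chi_\psi$ is a sum of $O(\log\Lambda)$ bump functions adapted to sectors. So its inverse Fourier transform has $L^1$ norm $O(\log\Lambda)$. For $\bw\in2Q$, use polar coordinates about $x$. The map $(|\omega|,v)\mapsto(q,s)$ has Jacobian $\approx1$, and the angle ranges over an interval of length $O(\rho)$. This gives (b).

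For (c), insert a smooth cutoff at scale $\rho$ that equals $1$ on the support of $f_{Q,\theta}$, and write $f_{Q,\theta}$ as a Fourier integral. Consider a frequency $\xi$ outside the cone in the definition of $\mathcal E$. By \eqref{grad}, the $(y,v)$-gradient of the phase is $\gtrsim\rho(\Lambda+|\xi|)$, while its Hessian is $O(\Lambda)$. As $\Lambda\rho^2\approx\Lambda^{2\eta_0}$, such frequencies contribute negligibly.

For the remaining frequencies we use Schur's test. The integral of $|\check\chi_\psi(q,s)|$ is $O(\rho)$ over a $\rho$-ball in $(y,v)$, and $O(\rho^2)$ over $2Q$. This gives (c).

By (c), the sum in (d) is $O(\rho^{-3}\int\mathcal E\circ\pi_2\,d\bw\,d\theta\,d\psi)$. Use $(y,v,\omega,\psi)$ as coordinates and fix $(y,v,\psi)$. Then $\xi$ is an affine function of $\omega$ with Jacobian $\gtrsim\nu^2$, and it lies in the plane $\xi_3=\sin\psi$. The requirement that $\xi/|\xi|$ lie in a given $C\rho$-cap confines $\xi$ to area $O(\rho\min(1,\rho/|\sin\psi|))$. Integration in $\psi$ gives measure $O(\rho^2\nu^{-2}\log\Lambda)$ in $(\omega,\psi)$, and (d) follows.
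\end{proof}

\subsection{Proof of Proposition \ref{level} in Setting (I)}
For each $Q$, dilate by $\Lambda$ and apply Lemma \ref{ruled} with $K=\rho^{-1}$ and
$$G^1=G^2=(C\log\Lambda)^{-1}\sum_{\theta,\psi}H_{Q,\theta,\psi}.$$
For small $\eta$, the hypotheses follow from (a) and (b). Summing over $Q$ with (d), we bound the level set by $C\rho^{2+c_1}\nu^{-2}(\log\Lambda)\|f\|_2^2$. This suffices when $\eta_0$ and $\eta$ are small compared with $c_1$.

\subsection{Proof of Proposition \ref{level} for $A=\sJ$}
Now $\Gamma(\theta,\psi)=(e(\theta-\psi),e(\psi))$. Put $\beta=\psi-\theta/2$. A fixed linear map turns $\Gamma$ into
$$\big(\cos\beta\;e(\theta/2),\ \sin\beta\;e(\theta/2)\big),$$
which is the cone of setting (II). Define
$$H_{Q,\beta}=\sum_\theta H_{Q,\theta,\beta+\theta/2},\qquad\beta\in\rho\mathbb Z/2\pi\mathbb Z.$$
The Fourier supports of the $H_{Q,\theta,\psi}$ have bounded overlap. We may restrict $\beta$ to one of $O(1)$ intervals of length $\frac1{100}$. Apply Lemma \ref{point} to $\sum_\beta H_{Q,\beta}$, with $K=\Lambda^{\eta_1}$ and $\eta\ll\eta_0\ll\eta_1\ll1$.

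Let $J\sim J'$ have length $h\ge K\rho$. After a rotation in $\beta$, both intervals lie in $[-6h,6h]$. Divide the first two frequency coordinates by $\Lambda$ and the last two by $\Lambda h$. This preserves the cone, separates $J$ and $J'$ by a distance $\approx1$, and turns the error $O(\Lambda\rho)$ into $O(K^{-1})$.

By (b), Lemma \ref{ruled} applies to $H_{Q,J}$ and $H_{Q,J'}$, divided by $C\log\Lambda$. Sum over $J\sim J'$ and $Q$, using (d). The points at which the second term of Lemma \ref{point} is $\gtrsim\Lambda^{-\eta}$ then have measure at most
\begin{equation}\label{bil}
CK^{-c_1}\rho^2(\log\Lambda)^2\|f\|_2^2 .
\end{equation}
At every other point of the level set, some $|H_{Q,\beta}|$ is at least $\kappa:=\Lambda^{-2\eta_1}$. We shall prove that
\begin{equation}\label{last}
\sum_{Q,\beta}|\{|H_{Q,\beta}|\ge\kappa\}|\lesssim\kappa^{-C}(\Lambda^4\rho^9)^{c_3}\rho^2\|f\|_2^2
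\end{equation}
with absolute constants $C,c_3>0$. Note that $\Lambda^4\rho^9\approx\Lambda^{-1/2+9\eta_0}$ and $\rho^2\approx\Lambda^{-1+2\eta_0}$. So \eqref{bil} and \eqref{last} prove the proposition when $\eta_1$, $\eta_0$ and $\eta$ are chosen small in this order.

\begin{lemma}\label{bracket}
The maps $\pi_1(\bw,\theta,\psi)=(\bw,\psi-\theta/2)$ and $\pi_2$ satisfy the hypothesis of {\rm(C)}.
\end{lemma}
\begin{proof}
Use the coordinates $(y,v,\omega,\psi)$, and identify $\R^2$ with $\mathbb C$. Let $\mathsf D$ and $\mathsf R$ generate the dilations and rotations of $\omega$. Put
$$U=-\ip\omega{\nabla_y}-\ip{iy}\omega\partial_v,\qquad V=-\ip{i\omega}{\nabla_y}-\ip y\omega\partial_v,\qquad Z=2|\omega|^2\partial_v .$$
The nonzero brackets among these fields are
$$[U,V]=Z,\quad[\mathsf R,U]=V,\quad[\mathsf R,V]=-U,$$
$$[\mathsf D,U]=U,\quad[\mathsf D,V]=V,\quad[\mathsf D,Z]=2Z .$$

Along a fibre of $\pi_1$, the quantities $x=y+\omega$, $|\omega|$, $v-\ip{ix}y$ and $\psi-\frac12\arg\omega$ are constant. Along a fibre of $\pi_2$, the point $(y,v)$ and the direction of $(e^{i\psi}\omega,\sin\psi)$ are constant. Both maps are submersions, and their fibres are tangent to
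$$X_1=\partial_\psi+2\mathsf R+2V-Z,\qquad X_2=\sin\psi\,(\partial_\psi-\mathsf R)+\cos\psi\,\mathsf D .$$
We compute
\begin{align*}
Y_0&:=\sin\psi\,X_1-X_2=\sin\psi\,(3\mathsf R+2V-Z)-\cos\psi\,\mathsf D,\\
Y_1&:=[X_1,Y_0]=\cos\psi\,(3\mathsf R+4V-3Z)+\sin\psi\,(\mathsf D+2U),\\
Y_2&:=-\tfrac14[Y_0,Y_1]=\sin2\psi\,U+\cos2\psi\,V-(\cos2\psi+\tfrac12)Z .
\end{align*}
Further,
\begin{align*}
[\sin\psi\,Y_1-\cos\psi\,Y_0,\ Y_2]&=Y_2-\tfrac32Z,\\
[\cos\psi\,Y_1+\sin\psi\,Y_0,\ Y_2]&=3(\sin2\psi\,V-\cos2\psi\,U)\pmod Z .
\end{align*}
So at every point the brackets span $Z$, and then $U$ and $V$. With $Y_0,Y_1$ they span $\mathsf R$ and $\mathsf D$, and with $X_1$ they span $\partial_\psi$.
\end{proof}

\begin{proof}[Proof of \eqref{last}]
For dyadic $\sigma>0$, let $S_\sigma$ be the set of pairs $(Q,\beta)$ such that
$$\|H_{Q,\theta,\beta+\theta/2}\|_2^2>\rho^3\sigma\quad\text{for at least $\kappa^2/\rho$ values of }\theta .$$
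Let $E_1$ be the union of the corresponding $O(\rho)$-boxes in the five-dimensional space of $(\bw,\beta)$, so that $|E_1|\approx\rho^5\#S_\sigma$. Let $E_2=\{\mathcal E>c\sigma\}$, so that $|E_2|\lesssim\rho^5\|f\|_2^2/\sigma$.

By (c), the set $\pi_1^{-1}(E_1)\cap\pi_2^{-1}(E_2)$ has measure $\gtrsim\kappa^2|E_1|$ inside a fixed compact set. Lemma \ref{bracket} and (C) therefore give $|E_1|\lesssim\kappa^{-C}|E_2|^{1+c_3}$ for some $c_3>0$. Since $\|f\|_2\lesssim1$, this reads
\begin{equation}\label{count}
\#S_\sigma\lesssim\kappa^{-C}\sigma^{-1}(\rho^5/\sigma)^{c_3}\|f\|_2^2 .
\end{equation}

Suppose that $(Q,\beta)\notin S_\sigma$. Discard the fewer than $\kappa^2/\rho$ exceptional $\theta$. By (b), this changes $H_{Q,\beta}$ by less than $\kappa/2$. By orthogonality, the rest has squared $L^2$ norm $O(\rho^2\sigma)$.

Each of its $O(\rho^{-1})$ terms has Fourier support of volume $O(\Lambda^4\rho^3)$. So by Bernstein's inequality, the rest is $O(\Lambda^2\rho^2\sigma^{1/2})$ pointwise. Hence $\{|H_{Q,\beta}|\ge\kappa\}$ has measure $O(\kappa^{-2}\rho^2\sigma)$. It is empty if $\sigma\le\sigma_0$, where $\sigma_0\approx\kappa^2(\Lambda\rho)^{-4}$ is a suitable dyadic number.

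For each pair with a nonempty set, take the largest $\sigma\ge\sigma_0$ with $(Q,\beta)\in S_\sigma$, and apply the last paragraph to $2\sigma$. The left side of \eqref{last} is then at most
$$C\kappa^{-2}\rho^2\sum_{\sigma\ge\sigma_0}\sigma\,\#S_\sigma ,$$
and \eqref{count} gives \eqref{last}.
\end{proof}

This completes the proof of Proposition \ref{local} for $d=2$.

\section{Lower Bounds in Main Theorems \ref{M1} and \ref{M2}}

The unbounded test functions below are increasing limits of functions in $C_c$.

\subsection{The Condition $p>\frac d{d-1}$}
This is Stein's example \cite{St}. Let $f=|y|^{1-d}/\log(1/|y|)$ on $\{|y|<\frac12,\ |v|<C\}$, and $f=0$ elsewhere. Then $f\in L^p$ for $p\le\frac d{d-1}$. But $\mathcal A_{|x|}f(x,u)=\infty$ for $1<|x|<2$ and $|u|<1$.

\subsection{The Condition $p>\frac{r+1}r$}
If $r=d$ there is nothing more to prove. Otherwise choose $\mu\ne0$ such that $B=A-\mu$ has rank $r$. Write
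$$f(y,v)=h(y,v-\mu|y|^2/2),\qquad u'=u-\ip{Ax}x+\mu|x|^2/2 .$$
For $y=x-t\omega$ we have $2\ip xy=|x|^2+|y|^2-t^2$. Hence
\begin{equation}\label{shear}
\mathcal A_tf(x,u)=\int_{S^{d-1}}h\big(y,\ u'-\mu t^2/2+\ip{Bx}y\big)\,d\sigma(\omega).
\end{equation}

Suppose that $1\le r\le d-1$. Following the idea in \cite{K}, let $y'$ be the projection of $y$ onto $\ran B$, and put $\varrho=|(y',v)|$. Let $h=\varrho^{-r}/\log(1/\varrho)$ on $\{\varrho<\frac12,\ |y|<3\}$, and $h=0$ elsewhere. Then $h\in L^p$ for $p\le\frac{r+1}r$.

For $|x|<\frac12$ and $1<2u'/\mu<4$, choose $t^2=2u'/\mu$. The last argument of $h$ in \eqref{shear} is then $O(|y'|)$. The image of $d\sigma$ under $\omega\mapsto y'$ has density bounded below near $0$. So \eqref{shear} is infinite.

\subsection{The Condition $r\ge2$}
If $r\le1$, then $\ip{Bx}y=\ip x{e_1}\ip y{e_0}$ for some vectors $e_0,e_1$ with $|e_0|=1$. By Besicovitch's construction and a dilation in the second variable, there are $c>0$ and a compact null set $\mathcal N\subset\R^2$ with the following property. For each $|\alpha|\le c$, the set $\mathcal N$ contains a segment
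$$\{(\zeta,b(\alpha)+\alpha\zeta):|\zeta|\le3\},\qquad|b(\alpha)|\le|\mu|/4 .$$

Let $h\in C_c$ equal $1$ on the compact null set $\{|y|\le3,\ (\ip y{e_0},v)\in\mathcal N\}$. For $p<\infty$ we can make $\|h\|_p$ as small as we like. For small $x$ and $2<2u'/\mu<3$, choose $t\in[1,2]$ with $u'-\mu t^2/2=b(\ip x{e_1})$. Then \eqref{shear} equals $\sigma(S^{d-1})$. So $\mathcal M_A$ is unbounded on $L^p$.

\section{Appendix}

We deduce the boundedness of $\mathcal M_A$ from Proposition \ref{local}, by the bootstrapping argument of Nagel, Stein and Wainger \cite{NSW}. The maps $(x,u)\mapsto(tx,t^2u)$ are automorphisms of $\mathbb G_A$, and $\mathcal A_t$ is a right convolution.

Let $M_nf=\sup_{2^{-n}\le t\le2^{1-n}}|\mathcal A_tf|$. Let $M_n^\Lambda$ be the corresponding dilate of $f\mapsto\sup_a|T_{m_\Lambda}f|$. The norm $\mathcal B_N$ of $\sup_{|n|\le N}M_n$ on $L^p$ is finite by Proposition \ref{local}. We must bound it uniformly in $N$.

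Take $\varphi\in C_c^\infty$ with integral one. Let $\varphi_n$ be its $L^1$-normalized dilate to scale $2^{-n}$, and put $f_n=f*(\varphi_n-\varphi_{n-1})$. By \cite{FS}, the Hardy--Littlewood operator $\mathfrak M$ of $\mathbb G_A$ and the square function $(\sum|f_n|^2)^{1/2}$ are bounded on $L^p$.

Write $f=f*\varphi_n+\sum_{j\ge1}f_{n+j}$. The mean value theorem and the cancellation of $\varphi_n-\varphi_{n-1}$ give
$$M_n(f*\varphi_n)\lesssim\mathfrak Mf,\qquad M_n^\Lambda f_{n+j}\lesssim2^{-j}\Lambda^C\,\mathfrak Mf .$$
So for each $\Lambda$ only the $O(\log2\Lambda)$ smallest values of $j$ remain.

By Proposition \ref{local} and scaling,
\begin{equation}\label{vv}
\Big\|\sup_{|n|\le N}M_n^\Lambda g_n\Big\|_p\lesssim\Lambda^{-c}\Big\|\Big(\sum|g_n|^p\Big)^{1/p}\Big\|_p .
\end{equation}
For $p\ge2$, take $g_n=f_{n+j}$ and sum over $j$ and $\Lambda$.

For $p<2$, note that
$$|k_{m_\Lambda}|\lesssim\Lambda^2(1+\Lambda|q|)^{-2}(1+\Lambda|s|)^{-2}|\chi_0(\omega)|.$$
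So $M_n^\Lambda$ is dominated by $\sum_{|n'-n|\le2}M_{n'}$, composed with the one-dimensional maximal operator in $v$. Thus the left side of \eqref{vv} is also $O(\mathcal B_N\|\sup_n|g_n|\|_p)$. Interpolation gives the bound
$$C\Lambda^{-cp/2}\mathcal B_N^{1-p/2}\Big\|\Big(\sum|g_n|^2\Big)^{1/2}\Big\|_p .$$
Summing as before, we obtain $\mathcal B_N\lesssim1+\mathcal B_N^{1-p/2}$. Hence $\mathcal B_N\lesssim1$, which completes the proof of both theorems.

\end{document}
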